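\documentclass[11pt,oneside]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ocp}{\operatorname{ocp}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\surf}{\mathbb{S}}
\newcommand{\cov}{\widetilde{\mathbb{S}}}
\newcommand{\fin}{\widehat{\mathbb{S}}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Stable sets and the odd cycle packing number]{The stable set problem is fixed-parameter tractable in the odd cycle packing number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a maximum stable set in an $n$-node graph without $k+1$ node-disjoint odd cycles can be found in time $f(k)\,n^{O(1)}$. No assumption is made on the genus. The same holds for integer node weights bounded by a function of $k$. For these weights, this answers a question of Fiorini, Joret, Weltge and Yuditsky, whose algorithm has an exponent that grows with $k$.

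The obstacle is that such graphs embed in a surface only up to vortices, in which many curves of a solution can meet. We prove that only a bounded number of meeting points have to be tried. The main tool is an exchange argument between partial solutions.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{odd cycle packing number} $\ocp(G)$ of a graph $G$ is the largest size of a family of pairwise node-disjoint odd cycles in $G$. The largest subdeterminant of the edge-node incidence matrix of $G$ equals $2^{\ocp(G)}$~\cite{GKS}. The stable set problem in graphs with $\ocp(G)\le k$ has therefore been a central test case for the conjecture that integer programs with bounded subdeterminants are solvable in polynomial time.

The case $k=1$ follows from the work of Artmann, Weismantel and Zenklusen~\cite{AWZ}. Conforti, Fiorini, Huynh, Joret and Weltge~\cite{CFHJW} treated every fixed $k$ in graphs of bounded genus. Fiorini, Joret, Weltge and Yuditsky~\cite{FJWY} then removed the bound on the genus. Their algorithm takes time $n^{g(k)}$, where $g$ involves the constants of the graph minor structure theorem, and they asked whether there is a fixed-parameter algorithm. Our main result provides one for the unweighted problem, and more generally for small weights.

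\begin{thm}\label{thm:main}
There are a computable function $f$ and a deterministic algorithm that, given integers $k,W$, an $n$-node graph $G$ with $\ocp(G)\le k$ and weights $w:V(G)\to\{0,\dots,W\}$, finds a maximum-weight stable set of $G$ in time $f(k,W)\,n^{O(1)}$.
\end{thm}

The exponent is an absolute constant, which we make no attempt to optimize. The question in~\cite{FJWY} is posed for arbitrary weights, and in that generality it remains open; see Section~\ref{sec:weights}.

Choi, Gorsky, Kim, McFarland and Wiederrecht~\cite{CGKMW} introduced \emph{OCP-treewidth}, a common generalization of treewidth and the odd cycle packing number. They solved the stable set problem in time $n^{g(k)}$ on graphs of OCP-treewidth at most $k$. Theorem~\ref{thm:main} carries over to this parameter.

\begin{cor}\label{cor:tw}
The maximum stable set problem is fixed-parameter tractable when parameterized by OCP-treewidth.
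\end{cor}

Theorem~\ref{thm:main} cannot be proved by deleting a few nodes to reach a bipartite graph, as Escher walls show~\cite{Reed}. Instead, one follows~\cite{CFHJW} and describes a stable set of an embedded graph by the edges that it does not touch. These edges form a system of dual curves in a prescribed homology class. This approach was developed further in~\cite{MSW,FKM}. For embedded graphs, a fixed-parameter algorithm is conjectured in~\cite{FKM}, where an announced proof by Barish is also reported.

A general graph with $\ocp(G)\le k$ has vortices. Curves may end in a vortex, and several curves that end at nearly the same place can share its cost. The dynamic program of~\cite{FJWY} stores many such places simultaneously, which puts $k$ into the exponent. We show that these places can be located one at a time. If two partial solutions of a suitable shape use different places, then they can trade parts, and this proves that one of them does not extend to the optimum. We then show that a bounded number of nodes meets the places used by all partial solutions that survive such comparisons.

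We take the passage from node weights to edge costs, its homological reading, and an Erd\H{o}s--P\'osa theorem from~\cite{CFHJW}. Bipartite vortices, small gadgets for the cells of a near-embedding, and guessing a solution on cutsets of a vortex all appear in~\cite{FJWY}. Our outer recursion is modelled on the decomposition of odd-minor-free graphs by Demaine, Hajiaghayi and Kawarabayashi~\cite{DHK}.

\subsection*{Organization of the paper}
Section~\ref{sec:basics} introduces networks on surfaces, and Section~\ref{sec:overview} outlines the algorithm. In Section~\ref{sec:reduction} we reduce the stable set problem to a cut problem in such networks. Sections~\ref{sec:homology} and~\ref{sec:homotopy} deal with the topology of an optimal cut, and Section~\ref{sec:pieces} splits it into pieces. The exchange argument is in Section~\ref{sec:exchange} and the piercing argument in Section~\ref{sec:piercing}. We assemble the algorithm in Section~\ref{sec:algorithm} and discuss large weights in Section~\ref{sec:weights}.

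\section{Basics on networks and surfaces}\label{sec:basics}

A quantity is \emph{bounded} if it is at most a computable function of the parameters ($k$ and $W$, or $\kappa$ below). A task is done \emph{efficiently} if its running time is a bounded multiple of a fixed polynomial in the input size.

A \emph{network} is a graph in which each edge $uv$ has a sign $\varepsilon(uv)\in\{\pm1\}$ and two non-negative costs. A \emph{colouring} is a map $x$ from the nodes to $\{\pm1\}$. It \emph{cuts} $uv$ if $x(u)\ne\varepsilon(uv)x(v)$. An edge can be cut in two ways, called its \emph{marks}, and each mark has one of the two costs. The cost of $x$ is the total cost of the marks that it uses. \emph{Switching} at a node negates its colour and the signs of its edges, and yields an equivalent network.

\begin{defn}
A \emph{surface network} consists of the following.
\begin{enumerate}[(i)]
\item A network $H$ that triangulates a compact connected surface $\surf$ with non-empty boundary. The signs around each triangle have product $+1$, and boundary edges have cost zero.
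\item For each boundary cycle $v_1\cdots v_q$, a network called its \emph{vortex}. Its nodes are partitioned into \emph{layers} $L_1,\dots,L_q$ with $L_i\cap V(H)=\{v_i\}$. There are sets $Z_i$ with $v_i\in Z_i\subseteq L_i$ such that each edge of the vortex lies in a layer or joins some $Z_i$ to $Z_{i+1}$. These edges, and the boundary edges $v_iv_{i+1}$ with $i<q$, are positive. The vortices are disjoint.
\end{enumerate}
It is \emph{$\kappa$-tame} if its costs are integers, the Euler genus, the number of boundary cycles and all $|Z_i|$ are at most $\kappa$, and
\begin{itemize}
\item[(T)] for every colouring $x$ and all layers $L_i,L_j$ of a vortex, the minimum cost of a colouring is at most $\kappa$ plus the cost of $x$ on the edges with no end in $Z_i\cup Z_j$.
\end{itemize}
A \emph{state} at $v_i$ is a colouring of $Z_i$.
\end{defn}

Let $\cov$ be the universal cover of $\surf$. Its deck group $\pi$ is a free group. We orient $\cov$ and switch so that all its edges are positive. There is then a homomorphism $s:\pi\to\{\pm1\}$ such that the colourings of $H$ are the $\pm1$-functions on $V(\cov)$ with $x(\gamma v)=s(\gamma)x(v)$ for all $\gamma\in\pi$. Functions on nodes or on oriented edges that obey this rule are \emph{equivariant}.

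A \emph{cocycle} is an equivariant antisymmetric function $z$ on the oriented edges of $\cov$ that sums to zero around each triangle. We write $\delta g(uv)=g(v)-g(u)$, so that a colouring $x$ has the cocycle $\delta x/2$. The sign of $z(e)$ specifies a mark of $e$. The cost of $z$ is the sum, over the edges $e$ of $H$, of $|z(e)|$ times the cost of this mark. It is convex and positively homogeneous in $z$.

A directed walk in the dual of $\cov$ marks each edge that it crosses by giving the colour $+1$ to the end on its left. Its projection to $\surf$ is a \emph{marked walk}. Marked walks meet boundary edges only at their ends. A marked walk that is closed, or that joins two boundary edges, defines an integer cocycle.

A colouring cuts zero or two edges of each triangle. Its cut edges in $H$ are therefore traced out by disjoint simple marked walks, which we call its \emph{curves}. A curve is closed or is an \emph{arc} between two boundary edges. The nodes in one component of the complement of a family of disjoint curves induce a connected graph.

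\section{Algorithm overview}\label{sec:overview}

Our goal is to solve the following problem efficiently.

\begin{prob}\label{prob:graph}
Given a graph $G$ with $\ocp(G)\le k$ and weights $w:V(G)\to\{0,\dots,W\}$, find a maximum-weight stable set.
\end{prob}

In Section~\ref{sec:reduction} we reduce it to the next problem, with $\kappa$ bounded.

\begin{prob}\label{prob:network}
Given a $\kappa$-tame surface network, find a colouring of minimum cost.
\end{prob}

We break ties in Problem~\ref{prob:network} as follows. Let $c_0$ denote the given costs. Number the nodes of the vortices $1,\dots,\nu$, and number the marks of the non-boundary edges of $H$ by $\nu+2,\nu+3,\dots$. Node $i$ pays $2^{-i}$ when its colour is $+1$, and mark $j$ pays an extra $2^{-j}$. Let $c$ denote the resulting costs. There is a unique $c$-optimal colouring $x^*$, and it is also $c_0$-optimal. It has no contractible closed curve, since recolouring the inside of an innermost one would lower its cost.

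The algorithm guesses the state of $x^*$ at a bounded number of boundary nodes, called \emph{pins}. The nodes $v_1$ and $v_q$ of each boundary cycle are always pins. The pins divide the boundary into paths, called \emph{segments}.

\begin{defn}
An arc is a \emph{pocket} if it cuts off a disc that contains no pin, and is \emph{essential} otherwise. The \emph{class} of an essential arc is its homotopy class when its ends may slide within their segments. A \emph{bundle} consists of all essential arcs of one class. It is \emph{thin} if it has one arc and \emph{thick} otherwise.

The ends of the essential arcs divide the boundary nodes into \emph{gaps}. A gap is \emph{free} if it contains no pin. Its \emph{trace} is the set of its nodes that are not inside a pocket.
\end{defn}

The arcs of a bundle are consecutive at both ends, and two consecutive arcs bound a \emph{strip}. We call the first and last arcs \emph{extreme}. By Euler's formula the number of bundles is bounded. The number of arcs in a bundle and the number of pockets need not be. All nodes in the trace of a free gap have the same colour.

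If we knew one node in the trace of each gap between two bundles, and the state there, then we could compute each bundle separately. These unknowns are the variables of an optimization problem with one constraint per bundle. If this problem has small treewidth, we solve it by dynamic programming. Otherwise we compute a short list of nodes, one of which lies in the trace of a free gap of $x^*$, and we branch on making that node a pin. A bounded number of such rounds will suffice.

\section{From graphs to surface networks}\label{sec:reduction}

\begin{prop}\label{prop:reduction}
If Problem~\ref{prob:network} can be solved efficiently, then so can Problem~\ref{prob:graph}.
\end{prop}

We first state the results that we use. An \emph{$h$-near-embedding} of $G$ consists of a set $A$ of at most $h$ nodes and a decomposition of $G-A$ into edge-disjoint subgraphs. Each subgraph is assigned a closed disc in a surface of Euler genus at most $h$, and some of its nodes are placed on the boundary of that disc. Different subgraphs, and different discs, meet only in such nodes. All but at most $h$ of the subgraphs are \emph{cells}: they have at most three such nodes, called their \emph{attachments}.

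The other subgraphs are the vortices, and they are pairwise disjoint. A vortex with nodes $v_1,\dots,v_q$ in this order around its disc is a union of edge-disjoint graphs $B_1,\dots,B_q$. Here $v_i\in B_i$, every node occurs in consecutive graphs $B_i$, and $B_i$ shares at most $h$ nodes with $B_{i+1}$. The attachments of $B_i$ are $v_i$ and the nodes shared with $B_{i-1}$ or $B_{i+1}$. The cells and the graphs $B_i$ are the \emph{parts}. The \emph{interior} of a part consists of its nodes other than attachments.

The next theorem is the step that is iterated in the algorithmic proofs of the graph minor structure theorem. One looks for a balanced separator of $Z$. If there is none, one finds a wall in the tangle of $Z$ and applies the local structure theorem to it.

\begin{thm}[\cite{KTW,GSW}]\label{thm:local}
For every $t$ there are computable $h\ge t$ and $\theta\ge 3h+1$ with the following property. Given a graph $G$ and a set $Z$ of $3\theta+1$ nodes, one can find one of the following in time $f(t)\,|V(G)|^{O(1)}$, with $f$ computable:
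\begin{enumerate}[(a)]
\item a set $X$ of at most $\theta$ nodes such that each component of $G-X$ has at most $2\theta$ nodes in $Z$;
\item a model of $K_t$ such that, whenever $|X|<t$, each component of $G-X$ that contains no branch set has at most $2\theta$ nodes in $Z$;
\item an $h$-near-embedding in which the interior of each part has at most $2\theta$ nodes in $Z$.
\end{enumerate}
\end{thm}

\begin{thm}[Geelen, Gerards, Reed, Seymour and Vetta~\cite{GGRSV}]\label{thm:odd}
For every $l$ there is a computable $t_0$ with the following property. If $G$ has a model of $K_t$ with $t\ge t_0$ and no odd $K_l$ minor, then there is a set $X$ with $|X|<8l$ such that the block of $G-X$ meeting all branch sets disjoint from $X$ is bipartite.
\end{thm}

\begin{thm}[{Conforti et al.~\cite[Sections 10 and 11]{CFHJW}}]\label{thm:EP}
In a graph with bounded odd cycle packing number that is embedded in a surface of bounded genus, one can efficiently find a bounded set of nodes meeting all $2$-sided odd closed walks.
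\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Put $l=3k+3$ and $b=8l+k$, and take $t>\max(t_0,2b)$. Note that $G$ has no odd $K_l$ minor. Given $Z$ with $|Z|\le 3\theta$, we compute the \emph{table} of $(G,Z)$, which lists a best stable set for each possible intersection with $Z$.

If $G$ has at most $3\theta$ nodes, we use brute force. Otherwise we enlarge $Z$ to $3\theta+1$ nodes and apply Theorem~\ref{thm:local}. We will recurse on disjoint sets $K$ with $|N(K)|\le\theta$ and $|K\cap Z|\le 2\theta$, computing the table of
\[
\bigl(G[K\cup N(K)],\ N(K)\cup(K\cap Z)\bigr).
\]
The sets $K\setminus Z$ are disjoint, and every call adds a node to $Z$. Hence the total number of calls is polynomial.

In case (a) we recurse on the components of $G-X$ and try all choices on $X\cup Z$.

In case (b), consider the bipartite block given by Theorem~\ref{thm:odd}. The subgraphs hanging at its different nodes are disjoint, so at most $k$ of them are non-bipartite. Thus, after deleting at most $b$ nodes, some branch set $B$ lies in a bipartite component. For this $B$, the two lifts of $G[B]$ to the bipartite double cover of $G$ are separated by at most $2b$ other nodes. We find such a branch set and separator by minimum cut computations, as in~\cite{JKW}. The separator projects to a set $X$ for which the component of $G-X$ containing $B$ is bipartite. We recurse on the other components, try all choices on $X\cup Z$, and solve the bipartite instances that remain.

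In case (c) we recurse on the interiors of the parts. We then construct a bounded set $F\supseteq A\cup Z$, and a tame surface network for each choice on $F$.

\emph{Making the parts bipartite.} Start with $F=A\cup Z$. Consider the parts $P$ that have an attachment outside $F$ and for which $P-F$ is non-bipartite. Choose a maximal family of them with the graphs $P-F$ disjoint, and add their attachments to $F$. The family has at most $k$ members, and every part under consideration has a new attachment in $F$. After boundedly many repetitions, each part either has all its attachments in $F$ or becomes bipartite when $F$ is deleted. Parts of the first kind are handled by their tables, and we remove them.

\emph{Choosing signs.} Fix a proper $\pm1$-colouring of $P-F$ for each remaining part $P$. A \emph{bridge} of $P-F$ is an edge between two attachments, or a component of the interior together with its edges to the attachments. For each inclusion-maximal attachment set of a bridge, create a star that joins a new centre to this set. Each leg gets the colour of its attachment as its sign. Assign every bridge to a star that covers its attachments.

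Disjoint cycles of sign $-1$ in the union of the stars yield disjoint odd cycles of $G$. If we subdivide the positive legs, this union is therefore a graph with odd cycle packing number at most $k$. The stars of the cells form a graph $S$ drawn in the surface. By Theorem~\ref{thm:EP}, there is a bounded set $X$ such that all facial walks of $S-X$ have sign $+1$.

Let $S'$ consist of the stars of the vortices and the boundaries of those faces of $S-X$ that contain a vortex disc, with $X$ deleted. Its embedded nodes lie on at most $h$ faces, and its vortices have bounded width. Hence $S'$ has bounded treewidth~\cite{Grohe}. In a graph of treewidth $\tau$ without $k+1$ disjoint odd cycles, at most $k(\tau+1)$ nodes meet all odd cycles. Using~\cite{RSV}, we thus find a bounded set $Y$ and a switching that makes all edges of $S'-Y$ positive. We add the attachments in $X\cup Y$ to $F$. If $X\cup Y$ contains any other node of a star, we put that whole star into $Y$ and its attachments into $F$.

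Draw a cycle of positive edges through $v_1,\dots,v_q$ along each vortex disc, shrinking the disc slightly and using new nodes in place of those in $F$. Remove the open discs. A face that contains no node of $Y$ is either a face of $S-X$ or is bounded by positive edges only. In both cases the product of the signs on its boundary is $+1$.

Cut a triangular hole in each of the at most $|Y|$ other faces, and one more hole if the surface has no boundary yet. The layers at these holes are single nodes. Sign the holes so that the product is $+1$ for every face. Signs on the boundary of a connected surface extend to a triangulation with positive triangles whenever their product is $+1$. We may therefore triangulate all faces with new nodes and edges. All edges added in the last two paragraphs have cost zero.

\emph{Choosing costs.} Fix a choice on $F$, and delete $F$ and the neighbours of the chosen nodes. By the theorem of Nemhauser and Trotter~\cite{NT}, we can further pass to an induced subgraph $G^\circ$ for which the all-$\frac12$ vector is an optimal fractional stable set. As in~\cite{CFHJW}, duality gives $y:E(G^\circ)\to\R_{\ge0}$ with $w(v)=\sum_{e\ni v}y(e)$ for all nodes $v$ of $G^\circ$. We may take $y$ half-integral. The weight of a stable set of $G^\circ$ equals $y(E(G^\circ))$ minus the $y$-value of the edges that it does not touch.

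Let the colour $+1$ mean membership in the stable set, before any switching. Make each edge $e$ of $G^\circ$ negative. Give it cost $2y(e)$ if both ends are out, and an integer cost $\Omega>2y(E(G^\circ))$ if both are in. The other nodes outside $F$ are kept, with cost zero on their edges. Minimum-cost colourings now give maximum-weight stable sets.

For a vortex, let $L_i$ be a private copy of $B_i-F$, or just the node $v_i$ if this part was removed. Let $Z_i$ consist of $v_i$ and the copies of the attachments. Join copies of the same node in consecutive layers by positive edges with both costs $\Omega$. The switching of $S'-Y$ extends to the bridges, and makes all edges of the vortex positive.

For a star of a cell, switch so that its legs and its bridges are positive. For a set $U$ of its attachments, let $\phi(U)$ be the least cost of these bridges when exactly the attachments in $U$ have colour $+1$. This is a minimum cut function. So it is submodular, and it vanishes on the empty set and on the full set $U_0$. Give the leg at $u$ the cost $\phi(\{u\})$ if it is cut with $u$ coloured $+1$, and $\phi(U_0\setminus\{u\})$ if it is cut the other way. Since $|U_0|\le3$, submodularity shows that minimizing over the colour of the centre gives exactly $\phi$. Thus the star replaces its bridges.

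\emph{Checking \textup{(T)}.} Let $x$ be a colouring whose cost on the edges avoiding $Z_i\cup Z_j$ is $C$. We may assume $C<\Omega$. Let $D$ be the set of nodes of $G^\circ$ with a copy in $Z_i\cup Z_j$. All copies of any other node have the same colour. Colour the bridges of each cell star optimally, pretending that $v_i$ and $v_j$, if they occur, agree with its centre. Then put all nodes of $D$ out. The result is a stable set of cost at most $C+2w(D)\le C+4(2h+1)W$. Hence the network is $\kappa$-tame for a bounded $\kappa$.
\end{proof}

From now on we work with an instance of Problem~\ref{prob:network}.

\section{Homology modulo a constant}\label{sec:homology}

We want to build solutions from walks that are computed independently and may cross. The walks must add up to the right homology class. We show that, after a linear correction of the costs, it is enough to know this class modulo a bounded number.

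Choose a bounded number of paths $W_1,\dots,W_r$ in $\cov$ between boundary nodes such that their translates, together with the boundary of $\cov$, form a connected set. Make their ends pins. Put $\lambda(z)=(z(W_1),\dots,z(W_r))$. For a colouring $\xi$ of the vortices, let $\lambda_0(\xi)_j$ be half the difference between the values of $\xi$ at the last and first node of $W_j$. A pocket has $\lambda=0$, because it encloses no pin.

Given an integer $m$, a \emph{relaxed solution} is a pair $(\xi,z)$, where $z$ is an integer cocycle that equals $\delta\xi/2$ on the boundary edges, such that the \emph{defect} $\eta=\lambda(z)-\lambda_0(\xi)$ is divisible by $m$. Given a linear function $\ell$ on $\R^r$, its cost is $c(\xi)+c(z)-\ell(\eta)$. A colouring is a relaxed solution of defect zero with the same cost. We write $\len(z)=c(z)-\ell(\lambda(z))$.

\begin{lem}\label{lem:relax}
We can efficiently find $\ell$ and a bounded $m$ such that
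\begin{enumerate}[(i)]
\item $\len(z)>0$ for every non-zero cocycle $z$ that vanishes on the boundary edges;
\item $x^*$ is the unique cheapest relaxed solution.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Lambda$ be the space of vectors $\lambda(z)$, where $z$ is a real cocycle vanishing on the boundary. For $v\in\Lambda$, let $\varphi(v)$ be the least cost of such a cocycle with $\lambda(z)=v$. Then $\varphi(v)>0$ for $v\ne0$, and $\varphi$ is the support function of a full-dimensional polytope $K$ in the dual space of $\Lambda$. We can optimize over $K$ by linear programming.

As in~\cite{Lenstra}, find a simplex in $K$ whose volume cannot be doubled by moving one vertex. All points of $K$ have barycentric coordinates of absolute value at most $2$. Let $\ell$ be the barycentre of the simplex, extended to $\R^r$, and put $C=2(r+1)$. Then $\ell-(p-\ell)/C$ lies in the simplex for every $p\in K$. Hence $\psi=\varphi-\ell$ satisfies
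\begin{equation}\label{eq:sym}
0<\psi(-v)\le C\,\psi(v)\qquad\text{for all }v\in\Lambda\setminus\{0\}.
\end{equation}
This gives (i). Put $m=2C+4$.

Let $(\xi,z)$ be a relaxed solution with defect $mv$. Write $z=\delta x/2$, where $x$ takes odd integer values on $V(\cov)$ and agrees with $\xi$ on one boundary component. By the choice of the paths $W_j$, we have $x\equiv\xi\pmod{2m}$ on the whole boundary, and $x$ is equivariant modulo $2m$.

If $v=0$, both statements hold without the modulus. Then $\xi$ and $\operatorname{sign}(x)$ form a colouring. Its cost is at most that of $(\xi,z)$, with equality only if $x=\operatorname{sign}(x)$. So $(\xi,z)$ is $x^*$ or is more expensive.

Suppose that $v\ne0$. For each even residue $j$ modulo $2m$, put
\[
z_j=\sum_{i\equiv j}\delta\one[x>i].
\]
Then $z=\sum_jz_j$ without cancellation. The functions $z_0$, $z_m$ and $z_j+z_{-j}$ are cocycles. For $j\ne0$, the function $z_j$ vanishes on the boundary and $\lambda(z_j)=v$. Thus each of the $C+1$ cocycles $z_j+z_{-j}$ with $0<j<m$ has $\len$ at least $2\psi(v)$.

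A real cocycle attaining $\varphi(-v)$ has the form $-z_m+\delta g$, where $g$ is equivariant and vanishes on the boundary. For $\vartheta$ uniform in $(0,1)$, consider
\[
u=-2z_m+\delta\bigl(\lfloor g+\vartheta\rfloor+\lceil g-\vartheta\rceil\bigr).
\]
This is an integer cocycle that vanishes on the boundary, and $\lambda(u)=-2v$. On each edge it is a sum of two unbiased roundings of $-z_m+\delta g$ to neighbouring integers. So its expected cost is at most $2\varphi(-v)$. By~\eqref{eq:sym}, some $\vartheta$ gives $\len(u)\le 2C\psi(v)$. Now $(\xi,z_0+z_m+u)$ has defect zero and is strictly cheaper than $(\xi,z)$.
\end{proof}

The \emph{length} of a marked walk is the sum of $\len$ over its single crossings. By (i), closed walks have positive length. We can thus efficiently find shortest marked walks with given ends and a given residue of $\lambda$ modulo $m$, by recording the residue along the walk.

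\section{Guessing homotopy classes}\label{sec:homotopy}

\begin{lem}\label{lem:classes}
For any bounded set of pins, we can efficiently list a bounded number of classes that include the classes of all bundles of $x^*$.
\end{lem}

\begin{proof}
Consider those $\gamma\in\pi$ that preserve the orientation, satisfy $s(\gamma)=1$, and for which a dual walk from a triangle to its image under $\gamma$ has $\lambda\equiv0\pmod m$. They form a subgroup of bounded index $d$. Let $\fin$ be the corresponding oriented cover of $\surf$. We lift the curves of $x^*$ to $\fin$ and direct them with $+1$ on their left.

Let $P$ be a subpath of a lifted curve that projects to a simple path in $\surf$. Replacing $P$ by a walk with the same ends in $\fin$ turns $x^*$ into a relaxed solution. By Lemma~\ref{lem:relax},
\begin{equation}\label{eq:unique}
\text{$P$ is the unique shortest directed walk between its ends in $\fin$.}
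\end{equation}

We use a tree--cotree construction; compare~\cite{EW}. Extend the dual graph of $\fin$ to the boundary edges, and grow a shortest-path forest from these edges. Delete non-forest edges as long as they separate two different faces, and then prune leaves in the interior of $\fin$. The remaining graph $K$ cuts $\fin$ into a disc. By Euler's formula it consists of a bounded number of \emph{branches}, each a single edge or a shortest directed path. Perturb the curves so that they avoid the ends of the branches and cross a branch at most once along each maximal common subpath.

Cut $\fin$ along the lifts of the essential arcs and closed curves, and let $R$ be one of the resulting regions. It has bounded genus and a bounded number of sides, and it lies on the same side of all its curves. A \emph{chord} is a portion of a branch in $R$ between two consecutive crossings with these curves. It is \emph{trivial} if it bounds a disc in $R$ together with a subpath of one curve. The chords are disjoint. Hence the non-trivial ones fall into a bounded number of families of parallel chords.

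We claim that each branch has a bounded number of chords in each family. This is clear for a single edge. Otherwise, consider the rectangles between consecutive chords of the branch in the family. Each has two sides on curves. A side whose projection is not a simple path covers an entire closed curve of $x^*$, and this happens in at most $2d$ of the rectangles. Suppose that there is a further rectangle. Its two sides on curves have opposite directions, so one of them runs from the earlier chord to the later chord of the branch. By~\eqref{eq:unique}, this side coincides with the branch between the two crossings. This contradicts the choice of the perturbation and proves the claim.

Now let $\beta$ be an arc bounding $R$. Push $\beta$ into $R$, going around the outermost trivial chords. The new arc crosses $K$ only near ends of non-trivial chords and near ends of the first and last portions of branches. These are boundedly many crossings. As $K$ cuts $\fin$ into a disc, only a bounded number of classes have such a representative, and we can list them.
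\end{proof}

Classes can be stored as reduced words in a free group, so we can efficiently test whether a given arc belongs to a listed class.

\section{Cutting the optimum into pieces}\label{sec:pieces}

Fix a bounded set of pins and the states of $x^*$ at these pins. We introduce a variable, called a \emph{corner}, for each free gap between two bundle ends. Its values are a node of the segment together with a state at that node. A value is \emph{true} if the node is in the trace of the gap and the state is that of $x^*$.

Each bundle end lies between two consecutive corners or pins, which delimit a \emph{stretch} of the segment. For true values, the \emph{piece} of a bundle consists of its arcs, the pockets on its two stretches, and the colouring of the layers along these stretches. The cost of a layer shared by two stretches is charged to one of them.

The \emph{type} of $x^*$ records the order of the bundle ends on each segment and the residue of $\lambda$ on the closed curves. For each bundle it also records the class, whether the bundle is thin, the colours on its two sides, and the residue of $\lambda$. By Lemma~\ref{lem:classes} there are boundedly many possibilities. Until Section~\ref{sec:algorithm} we assume that the type is known.

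\begin{prob}\label{prob:piece}
We are given one or two stretches, states at their ends, and a residue modulo $m$. Colour their layers, pair the cut boundary edges without crossings, and join each pair by a marked walk with the appropriate marks, so that $\lambda$ sums to the given residue. Minimize the cost of the layers and the edges between them, plus the length of the walks.
\end{prob}

Two stretches are regarded here as opposite sides of a rectangle, oriented as the class of the bundle dictates. Only the pairing has to be free of crossings; the walks may cross.

Problem~\ref{prob:piece} is solved efficiently by the usual dynamic program for non-crossing pairings. Its table is indexed by an interval of the concatenated stretches, the states at the two ends, and a residue. The rest of a layer with a given state is coloured by a minimum cut computation. A cheapest family of closed walks with a given residue is found by combining shortest closed walks for the individual residues.

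Each bundle thus defines a cost function of at most four corners. Segments without essential arcs, and the closed curves, contribute constants. For any values of the corners in the prescribed order, the solutions of these problems add up to a relaxed solution. Since the ends of the $W_j$ are pins, its cost differs from the sum of their costs by a constant. Lemma~\ref{lem:relax} therefore gives the following.

\begin{lem}\label{lem:pieces}
Fix a set of bundles. Give true values to some of their corners, including all corners shared with other bundles. Minimizing the total cost of these bundles over their remaining corners returns exactly the curves and colours of $x^*$ on their pieces. \qed
\end{lem}

A bundle is \emph{pendant} if one of its ends is the only bundle end on its segment. Let $d(I)$ be the number of ends of non-pendant bundles on the segment $I$.

\begin{lem}\label{lem:dp}
The minimization in Lemma~\ref{lem:pieces} can be done efficiently if each segment carries at most two ends of non-pendant bundles that have an unfixed corner.
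\end{lem}

\begin{proof}
A pendant bundle involves at most two corners, which are consecutive on one segment. Eliminate, one by one, the unfixed corners that belong only to pendant bundles. At most four unfixed corners remain on each segment, and the other bundles link the segments in paths and cycles. So the treewidth is at most an absolute constant.
\end{proof}

In particular, we find $x^*$ if $d(I)\le2$ for all $I$. Otherwise we examine a small part of $x^*$ more closely.

\begin{defn}\label{def:probe}
A \emph{probe} consists of a set of \emph{sealed} segments, a set of at most eight free gaps called \emph{watched}, and an extreme arc $\beta$ of a bundle. An arc is \emph{guarded} at one of its ends if both gaps next to that end are watched. We require:
\begin{enumerate}[(P1)]
\item a bundle with an end on a sealed segment either has both ends on sealed segments, or is thin and guarded at some end;
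\item $\beta$ is guarded at one end, and its other end is guarded or lies on a sealed segment.
\end{enumerate}
A bundle is \emph{kept} if one of its arcs ends on a sealed segment or next to a watched gap. A \emph{candidate} consists of values for the corners of the kept bundles and a solution of Problem~\ref{prob:piece} for each kept bundle. It is \emph{true} if it consists of pieces of $x^*$.
\end{defn}

The two gaps next to an extreme arc on the side facing away from its bundle are its \emph{outer} gaps.

\begin{lem}\label{lem:probe}
If $d(I)\ge3$ for some $I$, we can efficiently find a probe and a list of candidates that contains a true one. Each watched gap is next to a thin bundle, or next to an extreme arc both of whose outer gaps are free.
\end{lem}

\begin{proof}
Suppose that a thick bundle has an extreme arc $\beta$ with two free outer gaps. Then we watch the four gaps next to $\beta$ and seal nothing.

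Otherwise, each thick bundle has a gap with a pin on each of its two sides. If both gaps beside one end of such a bundle are free, then both gaps beside its other end contain pins, and the bundle is pendant.

Among the ends of non-pendant bundles on a segment, call those other than the first and the last \emph{middle} ends. The gaps beside a middle end are free, so its bundle is thin. Let $\mu>0$ be the number of middle ends.

Form a graph on the ends of the non-pendant bundles. Join the two ends of each bundle. On each segment $I$ with $d(I)\ge2$, also join the first and last end by an edge of weight $d(I)-2$. The components of this graph are paths and cycles, the middle ends have degree one, and the total weight is $\mu$. At least $\mu/2$ paths start at a middle end, so one of them has weight at most two.

Take such a path, and let $\beta$ be the thin bundle at its start. Seal the segments whose weighted edges it uses. If its other end is not a middle end, seal the segment of that end as well; this segment has $d(I)=1$. Also seal the other segment of every pendant bundle that ends on one of these segments. Watch the gaps next to the at most two middle ends of the path, and next to the at most two middle ends on sealed segments. Then (P1) and (P2) hold.

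In both cases at most twelve bundles have an arc ending next to a watched gap. Try all values of their at most $48$ corners. These include all corners shared with bundles that are not kept. The other kept bundles have both ends on sealed segments and no middle end. Lemmas~\ref{lem:pieces} and~\ref{lem:dp} finish the proof.
\end{proof}

We can discard candidates that do not look like a part of $x^*$. The \emph{filling} of a free gap consists of its pockets and the colouring of its layers. It is \emph{reduced} if its $c_0$-cost is at most $\kappa$ and it solves Problem~\ref{prob:piece} optimally for this one stretch, its own end states, and residue zero.

\begin{lem}\label{lem:cheap}
The filling of every free gap of $x^*$ is reduced.
\end{lem}

\begin{proof}
Optimality follows from Lemma~\ref{lem:relax}. Let the gap be $v_i,\dots,v_j$. Give the colour of its trace to all nodes in the layers $L_i,\dots,L_j$ and inside its pockets. This removes all cut edges of the filling, and every new cut edge has an end in $Z_i\cup Z_j$. Since $x^*$ is $c_0$-optimal, (T) bounds the $c_0$-cost of the filling by $\kappa$.
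\end{proof}

A candidate is \emph{regular} if it passes the following efficient tests.
\begin{itemize}
\item Its stretches appear in the order prescribed by the type, without overlap.
\item Its walks are simple and pairwise disjoint.
\item Each piece consists of pockets and of a bundle joining its two stretches. The class of this bundle, the colours on its sides, and whether it is thin agree with the type.
\item The fillings of its watched gaps are reduced.
\end{itemize}
True candidates are regular. For a regular candidate $A$, let $T(A)$ be the union of the traces of its watched gaps.

\section{Exchanges between candidates}\label{sec:exchange}

\begin{prop}\label{prop:exchange}
Given regular candidates $A,A'$ with $T(A)\cap T(A')=\emptyset$, we can efficiently name one of them that is not true.
\end{prop}

Let $z,z'$ be the cocycles of $A,A'$, and let $\xi,\xi'$ be their colourings of layers. Both colourings are defined along all sealed segments. An \emph{exchange} is an equivariant integer function $g$ on $V(\cov)$ that equals $(\xi'-\xi)/2$ on sealed segments, vanishes on the rest of the boundary, and satisfies
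\begin{equation}\label{eq:exchange}
\delta g(e)\in\{0,-z(e)\}+\{0,z'(e)\}\qquad\text{for every edge }e.
\end{equation}
It is \emph{proper} if $g\ne0$, or if $\xi$ and $\xi'$ differ on a layer along a sealed segment.

\begin{lem}\label{lem:exchange}
If $T(A)\cap T(A')=\emptyset$, then there is a proper exchange.
\end{lem}

Let us first see that this suffices.

\begin{proof}[Proof of Proposition~\ref{prop:exchange}]
The right-hand side of~\eqref{eq:exchange} is an interval of integers. So exchanges are the integer solutions of a system of inequalities $\pm g(u)\pm g(v)\le b$ with one variable per node of $H$. Such systems can be solved in polynomial time~\cite{LM}. By also trying each inequality $\pm g(v)\ge1$, we find a proper exchange.

Swap $\xi$ and $\xi'$ along the sealed segments, and replace $z,z'$ by $z+\delta g$ and $z'-\delta g$. Both candidates change. By~\eqref{eq:exchange}, marks are only moved from one candidate to the other, where they may cancel. Thus the sum of the two costs does not increase. Also $\lambda(\delta g)=0$, since $g$ vanishes at the pins. Choose a candidate whose cost does not increase. If it were true, the same change would turn $x^*$ into a different relaxed solution of no greater cost, contrary to Lemma~\ref{lem:relax}.
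\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exchange}]
We work in $\cov$, and lift all segments and all pieces of $A$. Two lifted pieces are adjacent if their stretches share a corner. A \emph{patch} is a connected family for this relation that is maximal. Since $A$ and $A'$ follow the same type, each patch $P$ of $A$ corresponds to a patch $P'$ of $A'$.

There is a function $\chi_P:V(\cov)\to\{\pm1\}$ whose marked curves are exactly those of $P$, and which agrees with $\xi$ on the stretches of $P$. To see this, start with the colour of one node of a stretch, and change colour across each curve of $P$. Agreement with $\xi$ spreads along a stretch, along an arc to the opposite stretch, and through a corner to an adjacent piece. Define $\chi_{P'}$ in the same way.

The curves of $P$ divide $\cov$ into \emph{rooms}. A room lies inside a pocket, or inside a strip, or is a \emph{main} room. The bundles of $P$ and $P'$ have the same classes and end in the same order. Hence their main rooms correspond, and corresponding main rooms have the same colour. We will repeatedly use the following fact. A segment on which a bundle does not end lies entirely on one side of that bundle, and this side is the same for $P$ and $P'$.

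A \emph{difference component} of $P$ is a component of the graph induced by $\{\chi_P>\chi_{P'}\}$ or by $\{\chi_P<\chi_{P'}\}$. It lies in a room $R$ of $P$ and a room $R'$ of $P'$ of opposite colours, and it contains no pin. For a union $X_P$ of difference components, put
\[
g_P=\tfrac12(\chi_{P'}-\chi_P)\,\one_{X_P}.
\]
Inspecting the colours at the two ends of an edge shows that
\[
\delta g_P(e)\in\{0,-\delta\chi_P(e)/2\}+\{0,\delta\chi_{P'}(e)/2\}.
\]

We will choose the sets $X_P$ compatibly with the action of $\pi$, and put $g=\sum_Pg_P$. A node at which $\chi_P\ne\chi_{P'}$ lies in a pocket, in a strip, or between two corresponding bundles. Each lifted piece accounts for finitely many such nodes, so the sum is finite at every node. Each edge is crossed by at most one lifted curve of $A$ and at most one of $A'$. Hence $g$ is equivariant and satisfies~\eqref{eq:exchange}. It remains to obtain the right boundary values and to make $g$ proper.

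\emph{Case 1: $\xi$ and $\xi'$ differ along a sealed segment.} Let $X_P$ be the union of the difference components of $P$ that meet a sealed segment. All pieces on a lifted sealed segment belong to one patch, and for every other patch $P$ we have $\chi_P=\chi_{P'}$ on that segment. Thus $g=(\xi'-\xi)/2$ on sealed segments.

Suppose that a difference component $X\subseteq R\cap R'$ meets a sealed segment $I$ and an unsealed segment $J$. Neither $R$ nor $R'$ lies inside a pocket. We claim that $P$ has a bundle joining $I$ and $J$. This is clear if $R$ or $R'$ lies in a strip. Otherwise they are main rooms of opposite colours, so some bundle separates $R$ from the room corresponding to $R'$. This bundle must end on both $I$ and $J$.

By (P1), the bundle is thin and is guarded at $I$ or at $J$. No other bundle joins $I$ and $J$, so only the two rooms next to it meet both segments. On the segment of the guarded end, the nodes of these rooms belong to the traces of watched gaps. Indeed, the neighbouring bundles and the pockets in those gaps belong to the patch. So $X$ contains a node that projects into $T(A)\cap T(A')$, a contradiction. Therefore $g$ vanishes on unsealed segments, and it is a proper exchange.

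\emph{Case 2: $\xi=\xi'$ along all sealed segments.} Take corresponding lifts $\beta,\beta'$ of the distinguished arc in $A$ and $A'$, lying in patches $P,P'$. Let them join segments $I$ and $J$ and be guarded at $I$. Choose left and right on $I$ so that a main room lies to their left. The two arcs end on different edges of $I$, since $T(A)\cap T(A')=\emptyset$. By symmetry, assume that $\beta'$ ends to the left of $\beta$.

Let $R$ be the room of $P$ immediately to the left of $\beta$, and let $p$ be its node at the end of $\beta$ on $I$. Let $R'$ be the room of $P'$ immediately to the right of $\beta'$, and let $p'$ be its node at the end of $\beta'$ on $I$. The rooms have opposite colours. As $p\in T(A)$ and $p'\in T(A')$, the node $p'$ is strictly to the left of $p$.

The next essential arc to the left of $\beta$ on $I$ belongs to another bundle of $P$. It ends on a segment $J'\notin\{I,J\}$ on the left side of $\beta$. So $R$ contains a path from $p$ to $J'$, and $R'$ contains a path from $p'$ to $J$. The ends of these paths interlace, and $\cov$ is simply connected. Hence the paths meet, and there is a difference component $X\subseteq R\cap R'$.

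The set $X$ lies between $\beta'$ and $\beta$, so it is finite and can meet the boundary only in $I$ and $J$. It avoids a segment at which $\beta$ is guarded, because $T(A)\cap T(A')=\emptyset$. It avoids sealed segments, because $\xi=\xi'$ there. By (P2), it contains no boundary node. Select the difference component $\gamma X$ of $\gamma P$ for each $\gamma\in\pi$, and nothing else. The resulting function $g$ vanishes on the boundary, so it is an exchange.

Finally, the edges leaving $X$ contain the edges crossed by a dual cycle. The lifted curves of $A$ are disjoint paths, so one of these edges $e$ has $z(e)=0$. Then $e$ is cut by $\chi_{P'}$, its end outside $X$ lies in no difference component of $P$, and $\delta g(e)=z'(e)\ne0$. Thus $g$ is proper.
\end{proof}

\section{Piercing the traces}\label{sec:piercing}

After applying Proposition~\ref{prop:exchange} exhaustively, the sets $T(A)$ of the remaining candidates intersect pairwise. This section turns that into a small hitting set.

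\begin{prop}\label{prop:pierce}
For every family of regular candidates whose sets $T(A)$ intersect pairwise, a bounded number of boundary nodes meets all the sets $T(A)$.
\end{prop}

If there were no pockets, traces would be intervals, and the next theorem would apply directly.

\begin{thm}[Alon~\cite{Alon}]\label{thm:alon}
A finite family of pairwise intersecting subsets of a line, each a union of at most $d$ closed intervals, can be pierced by $2d^2$ points.
\end{thm}

A trace can be broken up by arbitrarily many pockets. To deal with this, we show that reduced fillings that spread over a common range have few possible traces in the middle of that range. Put $\rho=9(2\kappa+1)$.

\begin{lem}\label{lem:windows}
Let $J_1,\dots,J_\rho$ be consecutive disjoint intervals of nodes of a segment. There is a bounded set of nodes that meets the trace of every reduced filling whose trace meets all the $J_i$.
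\end{lem}

\begin{proof}
Call the $J_i$ \emph{windows}. Since each window contains a node of the trace, the inside of a pocket meets at most two windows, and these are consecutive. A reduced filling cuts at most $\kappa$ edges at positive $c_0$-cost. Each such edge is associated with at most two windows, through its layers or its pocket. So one of $2\kappa+1$ disjoint blocks of nine consecutive windows is associated with none of them. It suffices to consider fillings with the same such block, renamed $J_1,\dots,J_9$, and the same colour on the trace.

Lift the segment and its layers to $\cov$. For each filling choose trace nodes $a\in J_1$ and $b\in J_9$. Let $Y$ be the set of nodes in the layers from $a$ to $b$, or inside the pockets between $a$ and $b$, whose colour differs from that of the trace. This part of the filling is itself optimal for Problem~\ref{prob:piece} with its end states. Any finite modification of $Y$ in $\cov$ and in the layers strictly between $a$ and $b$ that affects no other boundary node gives a competitor, once its closed curves are dropped.

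Let $O$ consist of the layers along $J_1\cup J_9$, and let $M$ consist of those along $J_4\cup J_5\cup J_6$. Draw an arrow from $u$ to $v$ if an edge $uv$ has positive $c_0$-cost when $v$ has the colour of the trace and $u$ does not. By the choice of the block,
\begin{equation}\label{eq:closed}
\text{an arrow that leaves one of the sets $Y$ has both ends in $O$.}
\end{equation}
Recall that the tie-breaking rule prefers the colour $-1$ on the vortex. If the sets $Y$ have this colour, a \emph{link} is a directed path from $M$ to $O$. Otherwise it is a directed path from $O$ to $M$. In both cases we require it to lie in the union of the sets $Y$ and to have no inner node in $M\cup O$. By~\eqref{eq:closed}, each link lies in a single set $Y$.

\emph{A set of at most $2\kappa$ nodes meets all links.} Consider disjoint links with an end in a layer along $J_1$. A \emph{hop} is a subpath of a link in $\cov$ between two successive boundary nodes. It lies inside a pocket, so its ends are in the same window or in consecutive windows. Hops do not cross. The intervals that they span are thus nested or have disjoint interiors.

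If no hop passes strictly over the last node of $J_2$, let $v_i$ be that node. Otherwise let $v_i$ be an end of a hop with the largest span among those that do. In both cases $v_i\in J_2\cup J_3$, and no hop passes strictly over $v_i$. So each of the links meets $Z_i$, and there are at most $\kappa$ of them. The same holds for $J_9$. Menger's theorem gives a set $C$ of at most $2\kappa$ nodes meeting all links.

\emph{The set $Y\cap C$ determines $Y\cap M$.} Suppose that $Y_1\cap C=Y_2\cap C$ and that some $v\in M$ lies in $Y_1\setminus Y_2$.

If the sets $Y$ have the preferred colour, let $U$ be the set of nodes reachable from $v$ within $Y_1\setminus Y_2$. It avoids $C$ and hence $O$. By~\eqref{eq:closed}, every arrow leaving $U$ enters $Y_2$. So replacing $Y_2$ by $Y_2\cup U$ costs nothing under $c_0$.

Otherwise let $U$ be the set of nodes that reach $v$ within $Y_1\setminus Y_2$. Again it avoids $C$ and $O$. By~\eqref{eq:closed}, no arrow enters $U$ from $Y_2$, and hence none from $Y_1\setminus U$. So replacing $Y_1$ by $Y_1\setminus U$ costs nothing under $c_0$.

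In either case some vortex nodes take the preferred colour and none loses it, which saves at least $2^{-\nu}$. The discs cut off by the pockets of one filling embed in $\surf$, so the new curves use each edge of $H$ at most twice. The perturbation on their marks is therefore less than $2^{-\nu}$. This contradicts optimality.

\emph{The set $Y\cap M$ determines the trace within $J_5$.} Suppose that $Y_1\cap M=Y_2\cap M$, and that $p\in J_5$ is in the trace of the first filling but inside a pocket of the second. Take the outermost such pocket. The nodes just inside it contain a connected subset of $Y_2$ that joins the first and last boundary node inside it. This subset is not contained in $Y_1$, since no pocket of the first filling encloses $p$.

So $Y_2\setminus Y_1$ has a component $X$ in $\cov$ inside this pocket. All boundary nodes inside the pocket are in $M$, and hence none of them is in $X$. Moving $X$ from $Y_2$ to $Y_1$ does not increase the sum of their costs. Both are optimal, so $Y_2\setminus X$ and $Y_2$ have equal cost. But they use different sets of marks, which the tie-breaking rule distinguishes. This is a contradiction.

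It follows that the fillings have at most $4^\kappa$ different traces within $J_5$. These are non-empty, and we pick one node from each.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pierce}]
We build a set $Q$ of boundary nodes, starting from the pins. If $Q$ misses $T(A)$, then it divides the watched traces of $A$ into \emph{blocks}: maximal subsets of one trace that are not separated by a node of $Q$.

Consider the candidates with $Q\cap T(A)=\emptyset$ and fewer than $8\rho$ blocks. Replace each block by the interval that it spans, and place all segments on one line. The resulting sets intersect pairwise. Add to $Q$ the piercing nodes given by Theorem~\ref{thm:alon}. Each candidate under consideration is now met by $Q$ or has gained a block.

After $8\rho$ repetitions, $Q$ is bounded and each candidate that it misses has at least $8\rho$ blocks. One of its at most eight watched traces then has $\rho$ blocks, and so meets $\rho$ consecutive intervals delimited by nodes of $Q$. Apply Lemma~\ref{lem:windows} to each of the boundedly many such sequences of intervals.
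\end{proof}

\section{Solving Problem~\ref{prob:network} efficiently}\label{sec:algorithm}

\begin{thm}\label{thm:network}
Problem~\ref{prob:network} can be solved efficiently.
\end{thm}

\begin{proof}
The initial pins are the nodes $v_1,v_q$ of each boundary cycle and the ends of the paths $W_j$. We try all states at these pins. Each round of the algorithm tries all types for the current pins and proceeds as follows.
\begin{enumerate}[(1)]
\item If $d(I)\le2$ for all segments $I$, compute a cheapest relaxed solution of this type using Lemma~\ref{lem:dp}. Record it if it is a colouring.
\item Otherwise compute a probe and its candidates by Lemma~\ref{lem:probe}. Discard the irregular candidates. Then discard candidates by Proposition~\ref{prop:exchange} until the sets $T(A)$ intersect pairwise.
\item Compute greedily a set $Q$ meeting all remaining sets $T(A)$. For each node of $Q$ and each state there, make that node a pin and start a new round.
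\end{enumerate}
Let $N$ be the input size. If all guesses are correct, a true candidate survives step~(2). By Proposition~\ref{prop:pierce} and the approximation guarantee of the greedy algorithm, $|Q|\le f_1(\kappa)\log N$ for a computable $f_1$. Moreover, some node of $Q$ is in the trace of a watched gap of $x^*$. We abandon any branch in which a step fails or $Q$ exceeds this bound.

It remains to bound the number of rounds along a branch of correct guesses. Call a gap \emph{special} if it is next to an extreme arc of a bundle for the initial pins. The number of special gaps is at most a bounded number $f_2(\kappa)$. We show by induction that each new pin lies in a special gap.

A new pin lies in a trace, so the pockets, essential arcs and gaps of $x^*$ never change. If all new pins so far are in special gaps, then each initial bundle has at most been split by separating its first arc, its last arc, or both. Therefore the gaps next to a thin current bundle are special. An extreme arc of a current bundle with two free outer gaps is extreme in its initial bundle, so the gaps next to it are special too. By Lemma~\ref{lem:probe}, all watched gaps are special. This completes the induction.

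Watched gaps are free, so no gap receives two new pins. Hence $x^*$ is recorded after at most $f_2(\kappa)+1$ rounds. We stop all branches at this depth and return the cheapest recorded colouring. The number of branches is at most $(f_3(\kappa)\log N)^{f_2(\kappa)+1}$ for a computable $f_3$, which is a bounded multiple of $N$.
\end{proof}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:network} and Proposition~\ref{prop:reduction}.

\begin{proof}[Proof of Corollary~\ref{cor:tw}]
Choi et al.~\cite{CGKMW} compute in fixed-parameter time a tree decomposition of bounded adhesion with the following property. Each bag $B$ has a bounded subset $A$ such that $\ocp(G[B\setminus A])$ is bounded and each component of $G-B$ has at most one neighbour in $B\setminus A$.

We run their dynamic program from the leaves. At a bag $B$, try all choices on $A$ and on the adhesion set to the parent. The best contribution of the children is a constant minus a sum of non-negative integer penalties, one for each further chosen node of $B$. Subtract the penalties from the unit weights, and delete nodes of negative weight. What remains is an instance of Theorem~\ref{thm:main} with $W=1$.
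\end{proof}

\section{Large weights}\label{sec:weights}

The bound on the weights is used only to establish (T), and (T) is used only in Lemma~\ref{lem:cheap}. It guarantees that a long filling has a range of zero cost, in which reachability determines the optimal colouring. Sections~\ref{sec:homology}, \ref{sec:homotopy} and~\ref{sec:exchange} hold for arbitrary costs.

To extend Theorem~\ref{thm:main} to arbitrary weights, it would therefore suffice to prove Proposition~\ref{prop:pierce} for optimal fillings of unrestricted cost. A piercing set of size $N^{o(1)}$ for each fixed $\kappa$ would be enough. We do not know whether such a set always exists.

\end{document}
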